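\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\def\dbar{\bar\partial}
\def\ddbar{\partial\dbar}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\V{{\mathcal V}}
\def\HH{{\mathcal H}_\omega}
\def\E{{\mathcal E}}
\def\Re{{\rm Re\,}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity and rank for long geodesics]{Rigidity and rank for long geodesics of K\"ahler metrics.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which generalized geodesic lines in the space of K\"ahler metrics are induced by holomorphic vector fields: they are those for which the slopes of the K-energy at the two ends add up to zero. Only finite energy is assumed. The reason is that in every K\"ahler class the K-energy has a regularization which is strictly convex modulo automorphisms on the whole finite energy space. We also prove that on a manifold of dimension $n$ every flat has dimension at most $n$ modulo constants, and that its Duistermaat--Heckman measure satisfies the Brunn--Minkowski inequality. Flats of dimension $n$ with finite K-energy slopes exist if and only if the K\"ahler class is a real combination of divisor classes.
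\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a compact connected complex manifold of dimension $n$, and $\omega$ is a K\"ahler form with $\int_X\omega^n=1$. We write $\omega_u=\omega+i\ddbar u$ and
$$
\HH=\{u\in C^\infty(X);\ \omega_u>0\}.
$$
The completion of $\HH$ for Darvas' metric $d_1$ is the space $\E^1$ of $\omega$-plurisubharmonic ($\omega$-psh) functions of finite energy, \cite{Da}. A curve $u_t$ is a {\it subgeodesic} if $(\tau,x)\mapsto u_{\Re\tau}(x)$ is $\omega$-psh, so that
$$
\Omega_u:=\omega+i\ddbar_{\tau x}u\geq 0 .
$$
By a {\it geodesic} we mean a subgeodesic in $\E^1$ that is maximal on every compact interval, given its endpoints. For bounded curves this is the equation $\Omega_u^{n+1}=0$. A {\it line} is a geodesic defined on all of $\R$. A geodesic is {\it induced} by a holomorphic vector field $V$, with complex flow $F_\tau$, if $\omega_{u_{\Re\tau}}=F_\tau^*\omega_{u_0}$.

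Berndtsson, \cite{B22}, proved that smooth lines in $\HH$ are induced by holomorphic vector fields, and recorded the conjecture that the same holds for generalized lines. His proof shows that the Mabuchi K-energy, $K$, is affine along a smooth line in $\HH$. Darvas and McCleerey, \cite{DM}, disproved the conjecture by constructing nontrivial lines on every polarized manifold. This leaves the problem of deciding which lines do come from vector fields.

Given a line $u_t$, there are unique geodesic rays $\rho^\pm_t$, $t\geq0$, starting at $0$, such that $d_1(\rho^\pm_t,u_{\pm t})$ is bounded, \cite{DL}. The {\it slopes} of the line are the radial K-energies
$$
K_\pm:=\lim_{t\to\infty}K(\rho_t^\pm)/t\in(-\infty,\infty].
$$
They are defined even if $K$ is infinite at every point of the line. Our first result solves the problem.

\begin{thm}\label{lines}
For every line $u_t$ in $\E^1$ we have $K_++K_-\geq0$, with equality if and only if the line is induced by a holomorphic vector field. If $K(u_0)<\infty$, this happens if and only if $K(u_t)$ is an affine function of $t$.
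\end{thm}

The last statement is false for rays. Berman, \cite{Berman}, found a $C^{1,1}$ ray on the Riemann sphere along which $K$ is affine, and which is not induced by any vector field. Thus $K$ is not strictly convex modulo automorphisms on $\E^1$. (See \cite{LLi} for a positive result on geodesics between minimizers.) We shall see that this defect disappears when $K$ is regularized. Let $E$ be the Aubin--Yau energy, and put
$$
D(v,u)=E(v)-E(u)+\int_X(u-v)\,\omega_v^n .
$$
This is Aubin's functional $I-J$ of $v$, with $u$ as reference point. For a constant $\Lambda>0$ we define
\be\label{KL}
K_\Lambda(u)=\inf_{v\in\E^1}\big(K(v)+\Lambda D(v,u)\big).
\ee

\begin{thm}\label{strict}
Let $\Lambda$ be larger than a constant depending on $(X,\omega)$. Then $K_\Lambda$ is finite and continuous on $\E^1$, and convex along geodesics. It satisfies $K_\Lambda\leq K$, and it has the same infimum and the same minimizers as $K$. It is affine along a geodesic in $\E^1$ if and only if the geodesic is induced by a holomorphic vector field.
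\end{thm}

In the anticanonical class of a Fano manifold the Ding functional has these properties. Its strict convexity is a theorem of Berndtsson, \cite{B15}, extended in \cite{BBEGZ} and \cite{LSWZ}, and in that class Theorem \ref{lines} can be deduced from it. Theorem \ref{strict} supplies such a functional in every K\"ahler class.

A minimizer in \eqref{KL} is one step of Rubinstein's Ricci iteration, \cite{Ru}, which was studied variationally by Zhang, \cite{Zhang}. A similar infimum, with the squared distance in place of $D$, was used by Streets, \cite{St}. The main analytic input in our proof is the a priori estimate of Chen and Cheng, \cite{CC}.

We turn to several time variables. A {\it flat} is a map $t\mapsto u_t$ from $\R^k$ to $\E^1$ such that $s\mapsto u_{a+s\theta}$ is a line for all $a,\theta\in\R^k$. Its {\it rank} is $k$ minus the dimension of the space of directions in which $\omega_{u_t}$ is constant. For regular flats it is shown in \cite{B22} that the image of the gradient $\partial_tu_t$ is convex, in analogy with the theorem of Atiyah and Guillemin--Sternberg.

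Flats of rank $n$ on polarized manifolds are constructed in \cite{DM}, where the study of general flats is proposed in connection with Donaldson's picture of $\HH$ as a limit of the symmetric spaces $SL_N/SU_N$. The ranks of these spaces tend to infinity, and Reboulet and Witt Nystr\"om, \cite{RbW}, have found flat cones of infinite dimension in the completion of $\HH$. Complete flats behave differently.

\begin{thm}\label{rank}
Every flat has rank $d\leq n$. There is a compact convex set $\Delta\subset\R^k$ of dimension $d$ which, for all $x$ outside a pluripolar set, is the closure of the subgradient image of $t\mapsto u_t(x)$. The Duistermaat--Heckman measure of the flat has support $\Delta$ and a density $f$ with respect to Lebesgue measure on $\Delta$. The function $f^{1/(n-d)}$ is concave if $d<n$, and $f$ is constant if $d=n$.
\end{thm}

The measure is defined in Section 4. For torus actions, concavity results of this kind are due to Okounkov, \cite{Ok}, and Graham, \cite{Gr}. In the completion of $\HH$ for Mabuchi's Riemannian metric, metric geodesics are geodesics in our sense, \cite{Da2}. Hence that completion contains no isometric copy of $\R^{n+2}$.

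Flats of maximal rank have a simple form, and they detect projectivity. We denote by $NS_\R(X)$ the real span of the integral classes in $H^{1,1}(X)$.

\begin{thm}\label{max}
(a) A flat of rank $n$ defined on $\R^n$ is given, outside a pluripolar set, by
$$
u_t=h_0+\Phi(t_1+h_1,\dots,t_n+h_n).
$$
Here $\Phi$ is a convex function on $\R^n$, and the currents $\omega+i\ddbar(h_0+\sum p_jh_j)$, $p\in\Delta$, are positive and carried by a pluripolar set.

(b) There is a flat of rank $n$ all of whose lines have finite slopes if and only if $[\omega]\in NS_\R(X)$. In that case $X$ is projective.
\end{thm}

We do not decide whether the condition on the slopes in (b) can be dropped. When $K_++K_-=0$ along every line of a flat, we recover the automorphism group. Let $\Aut_{red}(X)$ be the connected closed subgroup of $\Aut(X)$ generated by the holomorphic fields $V$ for which $V\rfloor\omega$ is $\dbar$-exact.

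\begin{cor}\label{torus}
The largest rank of a flat all of whose lines satisfy $K_++K_-=0$ is the dimension of a maximal compact torus in $\Aut_{red}(X)$. It equals $n$ if and only if $X$ is toric.
\end{cor}

In the next section we study $K_\Lambda$ and the minimizers in \eqref{KL}. Section 3 contains the proofs of Theorems \ref{lines} and \ref{strict}. There we also answer, in the negative, the question in \cite{B22} whether its curvature estimate for the K-energy extends to generalized geodesics. Theorem \ref{rank} is proved in Section 4, and the remaining statements in Section 5.

\section{A regularization of the K-energy.}

We begin with the known facts that we need, see \cite{Da}, \cite{BBEGZ}, \cite{BDL} and \cite{DR}.

The energy $E$ is strictly increasing on $\E^1$, and
\be\label{d1}
d_1(u,v)=E(u)+E(v)-2E(P(u,v)),
\ee
where $P(u,v)\in\E^1$ is the largest $\omega$-psh function below $u$ and $v$. Two points of $\E^1$ are joined by a unique geodesic, which has constant speed, and $d_1$ is convex along any pair of geodesics. The energy is convex along subgeodesics in $\E^1$, and affine exactly along geodesics. We have $\sup_Xu\leq C(1+d_1(u,0))$. For every $p$, $\int e^{-pu}\omega^n$ is bounded on bounded subsets of $\E^1$.

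The integral $\int u\,\omega_v^n$ is continuous on $\E^1\times\E^1$, and hence so is $D$. With $I(u,v)=D(u,v)+D(v,u)$ we have
$$
0\leq \frac{I}{n+1}\leq D\leq I\leq Cd_1,\qquad I(u,w)\leq C\big(I(u,v)+I(v,w)\big),
$$
and $I(u,v)=0$ only if $u-v$ is constant. On $\E^1_0:=\{E=0\}$ we have $d_1(v,0)\leq C(1+I(v,0))$.

The K-energy is normalized by $K(0)=0$. Like $D$, it is unchanged when constants are added to its argument. It is lower semicontinuous on $\E^1$ and convex along geodesics, \cite{BB}, \cite{BDL}. It differs by at most $C(1+d_1(v,0))$ from the entropy $\Ent(v)\geq0$ of $\omega_v^n$ relative to $\omega^n$. A bounded subset of $\E^1$ on which $K$ is bounded from above is relatively compact. The group $\Aut_0(X)$ acts on $\E^1_0$ by pulling back the forms $\omega_v$. This action preserves $d_1$ and $D$, and
\be\label{char}
K(g^*v)=K(v)+\chi(g)
\ee
for a continuous character $\chi:\Aut_0(X)\to\R$.

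Call a subgeodesic $\psi$ {\it strict} if it is smooth and $\Omega_\psi>0$. A subgeodesic $w$ that is Lipschitz in $(t,x)$ is, on compact subintervals of the interior, a uniform limit of strict subgeodesics with uniformly bounded first derivatives. To see this, apply Richberg's regularization to $(1-\delta)w+\delta t^2$ on the product of $X$ with an annulus, and average over the circle. Local convolutions and regularized maxima preserve a Lipschitz bound. Geodesics with endpoints in $\HH$ are Lipschitz, \cite{Chen}. Hence every geodesic is, on such subintervals, a uniform $d_1$-limit of strict subgeodesics.

Let now $\phi_t$ and $\psi_t$ be smooth curves in $\HH$. Define the $(1,0)$-field $V$ by $V\rfloor\omega_\phi=i\dbar\dot\phi$, and put
$$
c=\ddot\phi-|V|^2_\phi,\qquad Q_\psi(V)=\ddot\psi-2\Re V\dot\psi+|V|^2_\psi .
$$
Subscripts on norms and traces indicate the metric used. The quantity $Q_\psi(V)$ is the value at the vector $(1,-V)$ of the Hermitian form with matrix
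\be\label{matrix}
\begin{pmatrix}\ddot\psi&\dot\psi_{\bar b}\\ \dot\psi_a&(\omega_\psi)_{a\bar b}\end{pmatrix},
\ee
so it is nonnegative if $\psi$ is a subgeodesic. If $S_\phi$ is the scalar curvature and $\bar S$ its mean, then
\begin{align}
\frac{d^2}{dt^2}K(\phi)&=\int_X\big(|\dbar V|_\phi^2-c\,(S_\phi-\bar S)\big)\,\omega_\phi^n,\label{K2}\\
\frac{d^2}{dt^2}\big(D(\phi,\psi)+E(\psi)\big)&=\int_X\big(Q_\psi(V)+c\,(\tr_\phi\omega_\psi-n)\big)\,\omega_\phi^n.\label{D2}
\end{align}
The first formula is classical, as is $E(\phi)''=\int c\,\omega_\phi^n$. For the second, let $\V=\partial/\partial t-V$. By Stokes' theorem the derivative of $\int f\omega_\phi^n$ equals both $\int\V f\,\omega_\phi^n$ and $\int\bar\V f\,\omega_\phi^n$. Differentiating the definition of $V$ gives $\bar\V(V^a)(\omega_\phi)_{a\bar b}=c_{\bar b}$. For $f=\psi-\phi$ we therefore get
$$
\frac{d^2}{dt^2}\int f\,\omega_\phi^n=\int\bar\V\V f\,\omega_\phi^n=\int\big(Q_\psi(V)-c+c\,\tr_\phi i\ddbar f\big)\omega_\phi^n,
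$$
and \eqref{D2} follows on adding $E(\phi)''$.

\begin{lma}\label{joint}
If $v_t$ and $u_t$ are geodesics, then $D(v_t,u_t)$ is convex.
\end{lma}
\begin{proof}
By \eqref{D2}, $D(\phi,\psi)+E(\psi)+nE(\phi)$ is convex along a pair of strict subgeodesics. We pass to the limit, where the two energies are affine.
\end{proof}

Since $K(v)\geq-C(1+I(v,0))$, the inequalities for $I$ and $D$ show that
\be\label{coer}
K(v)+\Lambda D(v,u)\geq I(v,0)-C\big(1+I(u,0)\big)
\ee
when $\Lambda$ is large. We fix such a $\Lambda$. Comparing with $v=0$ and using compactness, we see that the infimum in \eqref{KL} is attained at some $w\in\E^1_0$. We call any such $w$ a {\it minimizer for $u$}. The minimizers for $u$ stay in a compact set when $u$ stays in a bounded set.

It follows that $K_\Lambda$ is finite and lower semicontinuous. It is also upper semicontinuous, being an infimum of continuous functions. Clearly $\inf K\leq K_\Lambda\leq K$. If $K_\Lambda(u)=\inf K$ and $w$ is a minimizer for $u$, then $D(w,u)=0$ and $u$ minimizes $K$.

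Let $u_t$, $0\leq t\leq1$, be a geodesic, and let $w_t$ be the geodesic joining a minimizer for $u_0$ to a minimizer for $u_1$. By Lemma \ref{joint},
\be\label{conv}
K_\Lambda(u_t)\leq K(w_t)+\Lambda D(w_t,u_t)\leq(1-t)K_\Lambda(u_0)+tK_\Lambda(u_1),
\ee
so $K_\Lambda$ is convex. Finally $K_\Lambda$ inherits \eqref{char}, so it is affine along geodesics induced by holomorphic vector fields. This proves all of Theorem \ref{strict} except the converse of the last assertion.

For the converse we need some regularity of the minimizers. We use the following results from \cite{CC}. Part (b) is the estimate for scalar curvature equations with singular right hand side, which first appeared in Section 2 of \cite{CC3}.

\begin{thm}[Chen--Cheng]\label{CC}
Let $\beta\geq0$ be a smooth closed $(1,1)$-form.

(a) If the K-energy twisted by $\beta$ is bounded from below and $d_1$-proper modulo constants, then there is $\phi\in\HH$ such that $S_\phi-\tr_\phi\beta$ is constant.

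(b) Write $\beta=\beta_0+i\ddbar f$ with $\sup f=0$, and let $\phi\in\HH$ satisfy $S_\phi-\tr_\phi\beta=R$. For every $p<\infty$ there is $p_0$, depending on $p$ and $n$, such that
$$
\|\log(\omega_\phi^n/\omega^n)+f\|_{W^{1,2p}}+\|\tr_\omega\omega_\phi\|_{L^p}
$$
is bounded in terms of $(X,\omega)$, $p$, and upper bounds for $\sup|\beta_0|$, $\sup|R|$, $\Ent(\phi)$ and $\int e^{-p_0f}\omega^n$.
\end{thm}

To reach a given minimizer by smooth solutions we add a second twisting term, a device adapted from \cite{BDL2}. For $u,u'\in\HH$ put
$$
G_{u,u'}(v)=K(v)+\Lambda D(v,u)+D(v,u').
$$
Up to a constant this is the K-energy twisted by the K\"ahler form $\beta=\Lambda\omega_u+\omega_{u'}$. By \eqref{coer} and Theorem \ref{CC}(a) there is $\phi=\phi(u,u')\in\HH$ with $E(\phi)=0$ and
\be\label{EL}
S_\phi-\bar S=\Lambda(\tr_\phi\omega_u-n)+(\tr_\phi\omega_{u'}-n).
\ee
Since $\beta>0$, the solution is unique and minimizes $G_{u,u'}$ on $\E^1$, \cite{BB}, \cite{BDL}. By \eqref{K2} and \eqref{D2} the Hessian of $G_{u,u'}$ at $\phi$ is $\int(|\dbar V|^2_\phi+|V|^2_\beta)\omega_\phi^n$. The linearization of \eqref{EL} is thus elliptic, self-adjoint and positive modulo constants. By the implicit function theorem, $\phi$ depends smoothly on parameters when $u$ and $u'$ do.

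\begin{prop}\label{reg}
Let $B$ be a bounded subset of $\E^1$. The constants below depend on $B$.

(a) If $u,u'\in B\cap\HH$ and $\phi=\phi(u,u')$, then $\omega_\phi^n\geq C^{-1}\omega^n$. Moreover $\tr_\omega\omega_\phi$ and $\tr_\phi\omega$ have $L^p$-norms at most $C_p$, for all $p<\infty$.

(b) Let $w$ be a minimizer for $u\in B$. If $u_j,w_j\in\HH$ tend to $u$ and $w$ in $\E^1$, then $\min G_{u_j,w_j}\to K_\Lambda(u)$. Moreover $\|w\|_{W^{2,p}}\leq C_p$ and $\omega_w^n\geq C^{-1}\omega^n$.
\end{prop}
\begin{proof}
From $G_{u,u'}(\phi)\leq G_{u,u'}(0)$ and \eqref{coer} we get upper bounds for $d_1(\phi,0)$ and $K(\phi)$, and hence for $\Ent(\phi)$. Apply Theorem \ref{CC}(b) with $\beta_0=(\Lambda+1)\omega$ and with $f$ equal to $\Lambda u+u'$ minus its supremum. For $p>n$ it bounds $\log(\omega_\phi^n/\omega^n)+f$ uniformly, which gives the lower bound for $\omega_\phi^n$. Then $\tr_\phi\omega\leq C(\tr_\omega\omega_\phi)^{n-1}$, and (a) follows.

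For (b), the potentials $\phi_j=\phi(u_j,w_j)$ lie in a compact set, and
$$
\limsup\min G_{u_j,w_j}\leq\lim G_{u_j,w_j}(w)=K_\Lambda(u).
$$
Along a subsequence with $\phi_j\to\phi$ we have
$$
\liminf\min G_{u_j,w_j}\geq K(\phi)+\Lambda D(\phi,u)+D(\phi,w)\geq K_\Lambda(u)+D(\phi,w).
$$
Hence the minima converge to $K_\Lambda(u)$, and $\phi=w$. The bounds for $w$ follow from (a) and the $L^p$ estimates for the Laplacian.
\end{proof}

\section{Geodesics along which the regularized energy is affine.}

We complete the proof of Theorem \ref{strict} in a slightly more precise form.

\begin{thm}\label{kernel}
If $K_\Lambda$ is affine along a geodesic $u_t$, there is a unique holomorphic vector field $V$ on $X$ such that
\be\label{ker}
(\partial/\partial\tau-V)\rfloor\Omega_u=0 .
\ee
This field induces the geodesic, and $V\rfloor\omega$ is $\dbar$-exact.
\end{thm}

Uniqueness comes from the following observation. If $Y$ is a holomorphic field and $v\in\E^1$, then
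\be\label{faithful}
Y\rfloor\omega_v=0\quad\hbox{implies}\quad Y=0.
\ee
Indeed, near a point where $Y\neq0$ the closed current $\omega_v$ would be pulled back from a space of dimension $n-1$. The non-pluripolar measure $\omega_v^n$ would then vanish, although it has mass one.

By uniqueness it suffices to treat a compact interval, say $[0,1]$. We first find $V$ for a geodesic of minimizers. As in \cite{B15}, it arises as a limit of smooth fields that are almost holomorphic.

Let $w_t$ be as in \eqref{conv}. Both inequalities there are now equalities. So $w_t$ is a minimizer for $u_t$ for each $t$, and the convex functions $K(w_t)$ and $D(w_t,u_t)$ are both affine. By Proposition \ref{reg}(b), $w_t$ is bounded in $C^1(X)$ and $\omega_{w_t}$ is positive definite almost everywhere. A geodesic with bounded endpoints is Lipschitz in $t$, so $w$ is Lipschitz on $[0,1]\times X$.

Fix a compact interval $J\subset(0,1)$. On a slightly larger interval choose strict subgeodesics $u^j$ and $w^j$ such that $u^j_t\to u_t$ uniformly in $d_1$, and $w^j\to w$ uniformly with bounded first derivatives.

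\begin{lma}\label{almost}
There are smooth $(1,0)$-fields $V_j$ on $X$, depending smoothly on $t$, such that
$$
\int_J\|\dbar V_j\|^2_{L^{3/2}(X,\omega)}\,dt\to0,\qquad\int_J\int_XQ_{w^j}(V_j)\,\omega^n\,dt\to0 .
$$
\end{lma}
\begin{proof}
Let $\phi^j_t=\phi(u^j_t,w^j_t)$, and define $V_j$ by $V_j\rfloor\omega_{\phi^j}=i\dbar\dot\phi^j$. Consider
$$
N_j(t)=G_{u^j_t,w^j_t}(\phi^j_t)+\Lambda E(u^j_t)+E(w^j_t).
$$
We compute $N_j''$ from \eqref{K2} and \eqref{D2}. The terms containing $c$ cancel because of \eqref{EL}, and we are left with
$$
N_j''=\int_X\big(|\dbar V_j|^2_{\phi^j}+\Lambda Q_{u^j}(V_j)+Q_{w^j}(V_j)\big)\,\omega_{\phi^j}^n .
$$
All three terms are nonnegative. By Proposition \ref{reg}(b) the convex functions $N_j$ tend to the affine function $K_\Lambda(u_t)+\Lambda E(u_t)$ in a neighbourhood of $J$. Hence $\int_JN_j''\,dt\to0$. To conclude we use Proposition \ref{reg}(a), the pointwise bound
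$$
|\dbar V_j|_\omega^2\leq(\tr_\omega\omega_{\phi^j})(\tr_{\phi^j}\omega)\,|\dbar V_j|^2_{\phi^j},
$$
and H\"older's inequality.
\end{proof}

The trace of the matrix \eqref{matrix} for $\psi=w^j$ is bounded in $L^1(J\times X)$. The lemma and Cauchy's inequality for this positive matrix give
\be\label{two}
\ddot w^j-V_j\dot w^j\to0,\qquad i\dbar\dot w^j-V_j\rfloor\omega_{w^j}\to0\qquad\hbox{in }L^1(J\times X).
\ee
Write $V_j=H_j+R_j$, where $H_j$ is, for each $t$, the $L^2(\omega)$-projection of $V_j$ to the space of holomorphic fields. By ellipticity
$$
\|R_j\|_{W^{1,3/2}}\leq C\|\dbar V_j\|_{L^{3/2}} .
$$
Pair $R_j\dot w^j$ or $R_j\rfloor\omega_{w^j}$ with a smooth test form on $X$ and integrate by parts once. Since the first derivatives of $w^j$ are bounded, the result is at most $C\|R_j\|_{W^{1,3/2}}$ in absolute value, and this tends to zero in $L^1(J)$. So \eqref{two} remains true with $H_j$ in place of $V_j$, in the sense that the pairings with smooth forms on $X$ tend to zero in $L^1(J)$.

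Let $Y_1,\dots,Y_r$ be a basis of the holomorphic fields, possibly empty, and write $H_j=\sum_a\xi_j^a(t)Y_a$. Put
$$
\Gamma_{ab}(t)=\int_X\langle Y_a,Y_b\rangle_{w_t}\,\omega^n,\qquad \zeta_b(t)=\int_X(\bar Y_b\dot w_t)\,\omega^n,
$$
where all derivatives on $X$ are moved to the smooth factors. Define $\Gamma^j$ and $\zeta^j$ in the same way from $w^j$. The matrix $\Gamma$ is Lipschitz and positive definite, and $\Gamma^j\to\Gamma$ uniformly. By convexity in $t$, $\dot w^j\to\dot w$ boundedly and almost everywhere, so $\zeta^j\to\zeta$ in $L^1(J)$.

Evaluating the second relation in \eqref{two} on $\bar Y_b$, we find that $\xi_j\Gamma^j-\zeta^j\to0$ in $L^1(J)$. Therefore $\xi_j$ converges in $L^1(J)$ to the bounded function $\xi=\zeta\Gamma^{-1}$. With $H=\sum\xi^a(t)Y_a$ we obtain, as distributions on $(0,1)\times X$,
\be\label{limit}
\ddot w=H\dot w,\qquad i\dbar\dot w=H\rfloor\omega_w .
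\ee

The field $H$ does not depend on $t$. Indeed, since $H$ is holomorphic on $X$, the first equation gives
$$
\zeta_b'=\int_X\bar Y_b(H\dot w)\,\omega^n=\sum_a\xi^a\Gamma_{ab}' .
$$
Thus $\zeta$ is Lipschitz, and so is $\xi$. Differentiating $\xi\Gamma=\zeta$ we get $\xi'\Gamma=0$.

Put $V=H/2$. Then \eqref{limit} says that $(\partial/\partial\tau-V)\rfloor\Omega_w=0$. It also shows that $H\rfloor\omega=i\dbar(\dot w-Hw)$ is $\dbar$-exact.

It remains to pass from $w$ to $u$. Let $\Psi(\tau,x)=(\tau,F_{-\tau}(x))$. The closed positive current $\Psi^*\Omega_w$ is annihilated by $\partial/\partial\tau$, so it is the pullback of a current $\sigma$ on $X$, and $\sigma=F_{-\tau}^*\omega_{w_t}$ for all $\tau$. With $h=(u-w)\circ\Psi$ we have
$$
\Psi^*\Omega_u=\sigma+i\ddbar_{\tau x}h\geq0 .
$$
Hence $h(\cdot,x)$ is subharmonic, or identically $-\infty$, for every $x$. On the other hand
$$
\int_Xh(\tau,\cdot)\,\sigma^n=\int_X(u_t-w_t)\,\omega_{w_t}^n=D(w_t,u_t)+E(u_t)
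$$
is harmonic in $\tau$, and $\sigma^n$ dominates a volume form. So for each disk the submean inequality for $h(\cdot,x)$ is an equality for almost every $x$. This means that $h_{\tau\bar\tau}=0$.

A positive current with vanishing $d\tau\wedge d\bar\tau$-coefficient is annihilated by $\partial/\partial\tau$. Applied to $\Psi^*\Omega_u$, this is \eqref{ker}. It also shows that $F_{-\tau}^*\omega_{u_t}$ is independent of $\tau$, and by continuity this holds up to the endpoints. Theorems \ref{kernel} and \ref{strict} are proved.

\begin{proof}[Proof of Theorem \ref{lines}]
We may subtract an affine function of $t$ and assume that $E(u_t)=0$. By convexity $K(\rho_t^\pm)\leq K_\pm t$, so
$$
K_\Lambda(u_{\pm t})\leq K(\rho^\pm_t)+\Lambda D(\rho_t^\pm,u_{\pm t})\leq K_\pm t+C,\qquad t>0 .
$$
The two slopes at infinity of a convex function on $\R$ have a nonnegative sum, which vanishes only if the function is affine. Thus $K_++K_-\geq0$, and in case of equality Theorem \ref{kernel} applies. It also applies if $K(u_t)$ is affine, since $K_\Lambda\leq K$.

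For the converse we note that if $d_1(v_T,u_T)$ is bounded as $T\to\infty$, then
\be\label{slope}
K_+\leq\liminf_{T\to\infty}K(v_T)/T .
\ee
Indeed, by the convexity of $d_1$ the geodesics from $0$ to $v_T$, parametrized by $[0,T]$, converge to $\rho^+$, and $K$ is convex and lower semicontinuous. If the line is induced by a field with flow $F_\tau$, take $v_T=F_T^*0$. By \eqref{char} we get $K_+\leq\chi(F_1)$, and in the same way $K_-\leq-\chi(F_1)$. Hence $K_++K_-=0$. Also $K(u_t)=K(u_0)+t\chi(F_1)$.
\end{proof}

{\bf Remark:} Theorem 4.2 of \cite{B22} states that along a regular geodesic $i\ddbar K(u_\tau)$ either vanishes or is a metric of curvature below a negative constant. If this held for generalized geodesics, $K$ would be affine along every line on which it is finite. But $K$ is finite along the smooth lines of \cite{DM}, and on a manifold without holomorphic vector fields Theorem \ref{lines} shows that it is not affine along them. \qed

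\section{Flats and their Duistermaat--Heckman measures.}

We use the Legendre transform in the time variables, as Ross and Witt Nystr\"om, \cite{RW}, did for rays, and Darvas and McCleerey for lines. The plan is to identify the Duistermaat--Heckman measure of a convex set with a Monge--Amp\`ere mass.

Products of currents are non-pluripolar products, \cite{BEGZ}. They are multilinear, and local in the plurifine topology. For an $\omega$-psh function $\phi$ we write $\vol\phi=\int_X\omega_\phi^n$, and we put $\vol(-\infty)=0$. The mass $\int\omega_{\phi_1}\wedge\dots\wedge\omega_{\phi_n}$ does not decrease if $\phi_j$ is replaced by $\phi_j'\geq\phi_j-C$, \cite{WN}, \cite{DDL1}. It is at least $\prod(\vol\phi_j)^{1/n}$, \cite{DDL2}, and consequently $\vol^{1/n}$ is concave.

Let $u_t$ be a flat. Then $E(u_t)$ is affine. The function $d_1(u_t,u_0)$ is convex and homogeneous, so $\sup_Xu_t\leq C+L|t|$ for some $L$. For each $x$, the function $t\mapsto u_t(x)$ is either identically $-\infty$, or convex and therefore $L$-Lipschitz. Put
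$$
\hat u_p=\inf_{t\in\R^k}(u_t-t\cdot p),\qquad\hbox{so that}\qquad u_t=\sup_{|p|\leq L}(\hat u_p+t\cdot p).
$$
The function $\hat u_p(x)$ is concave in $p$ and upper semicontinuous in $(p,x)$. We have not assumed that $u$ is $\omega$-psh on $\C^k\times X$, so the next lemma needs an argument.

\begin{lma}
Each $\hat u_p$ is $\omega$-psh or identically $-\infty$.
\end{lma}
\begin{proof}
We claim that if $v_t$ and $v_t'$ are flats with bounded difference, then $P_t=P(v_t,v'_t)$ is a flat. The function $d_1(v_t,v_t')$ is convex and bounded, hence constant, so $E(P_t)$ is affine by \eqref{d1}. The geodesic from $P_a$ to $P_b$ lies below $v$ and $v'$, hence below $P_t$. It has the same energy as $P_t$, so the two coincide.

Replacing $u_t$ by $u_t-t\cdot p$, we may take $p=0$. By Kiselman's minimum principle, $\min_{|s|\leq R}u_{t+se_1}$ is $\omega$-psh. By maximality of geodesics it equals $P(u_{t-Re_1},u_{t+Re_1})$, so it is a flat. Repeating this for $e_2,\dots,e_k$, we see that the minimum of $u_t$ over $[-R,R]^k$ is $\omega$-psh. Now let $R\to\infty$.
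\end{proof}

Let $\Delta'$ be the convex set of $p$ with $\hat u_p\not\equiv-\infty$, and let $\Delta$ be its closure. The subgradient image of $t\mapsto u_t(x)$ has the same closure as $\{p;\ \hat u_p(x)>-\infty\}$. Using a countable dense subset of $\Delta'$, we see that this closure is $\Delta$ for $x$ outside a pluripolar set. The form $\omega_{u_t}$ is constant in a direction $\theta$ exactly when $\theta\cdot p$ is constant on $\Delta$. Hence the rank is $\dim\Delta$.

For a continuous function $g$ on $\R^k$ and a compact convex set $A$ we put
$$
u^g_t=\sup_{p}\big(\hat u_p-g(p)+t\cdot p\big),\qquad u_t^A=\sup_{p\in A}\big(\hat u_p+t\cdot p\big).
$$
These suprema are upper semicontinuous, since $p$ ranges over a compact set. So they are $\omega$-psh on $\C^k\times X$, unless identically $-\infty$. In particular this holds for $u$ itself.

If $u'$ is $\omega$-psh on $\C^k\times X$, depends only on $t=\Re\tau$ and $x$, and $u'-u$ is bounded, then $u'$ is a flat. Indeed $E(u_t')-E(u_t)$ is convex and bounded, hence constant. In particular every $u^g$ is a flat. If $g$ is convex, with Legendre transform $g^*$, the minimax theorem gives
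\be\label{infconv}
u^g_t=\inf_a\big(u_{t-a}+g^*(a)\big).
\ee

The measure $\omega_{u_0}^n$ may be carried by the set where $u_t$ is not differentiable in $t$. We therefore first pass to $\tilde u:=u^{q}$, where $q(p)=|p|^2/2$. If $u_0(x)>-\infty$, then $\hat u_p(x)-q(p)$ has a unique maximum point $\pi(x)\in\Delta$, which is the gradient of $\tilde u_t(x)$ at $t=0$. Since $\hat u_p-q(p)\leq\tilde u_0-|p-\pi|^2/2$, we have for smooth $g$
\be\label{expand}
u_0^{q+sg}=\tilde u_0-s\,g\circ\pi+O(s^2),
\ee
uniformly on $\{u_0>-\infty\}$. In particular $\pi$ is plurifine continuous there. We define the {\it Duistermaat--Heckman measure} of the flat by
$$
\mu=\pi_*(\omega_{\tilde u_0}^n).
$$

\begin{lma}\label{DH}
For smooth convex $g$ we have $\int g\,d\mu=-\lim_{s\to\infty}E(u_0^{sg})/s$. In particular, two flats with bounded difference have the same measure.
\end{lma}
\begin{proof}
The curve $\gamma_s=u_0^{q+sg}$, $s\geq0$, is a subgeodesic. By \eqref{infconv} it is also the infimum of the geodesics $s\mapsto\tilde u_{-sa}+sg^*(a)$. The geodesic between two of its points lies below all of these, so $\gamma_s$ is a geodesic, and $E(\gamma_s)$ is affine.

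We compute the slope at $s=0$. Since $D\geq0$,
$$
\int(\gamma_s-\gamma_0)\,\omega_{\gamma_s}^n\leq E(\gamma_s)-E(\gamma_0)\leq\int(\gamma_s-\gamma_0)\,\omega^n_{\gamma_0}.
$$
By \eqref{expand}, $g\circ\pi$ is a uniform limit of linear combinations of functions in $\E^1$. Hence $\int g\circ\pi\,\omega_{\gamma_s}^n$ is continuous in $s$, and the slope is $-\int g\,d\mu$. This proves the formula, since $\gamma_s-u_0^{sg}$ is uniformly bounded.

If $|u'-u|\leq C$, then $|(u')^{sg}-u^{sg}|\leq C$ for all $s$. As smooth convex functions determine a compactly supported measure, the last statement follows.
\end{proof}

Thus $\mu$ does not depend on the choice of origin in $\R^k$. For a flat of class $C^1$ the same computation can be made without $q$, and shows that $\mu$ is the measure $(\partial_tu_t)_*\omega_{u_t}^n$ of \cite{B22}, up to normalization.

\begin{prop}\label{mass}
For every compact convex set $A$, with interior $A^\circ$,
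$$
\mu(A^\circ)\leq\vol u_0^A\leq\mu(A).
$$
\end{prop}
\begin{proof}
Let $\tilde u_t^A=\sup_{p\in A}(\hat u_p-q(p)+t\cdot p)$. It differs from $u_t^A$ by a bounded amount, so it has the same mass. On the plurifine open set $\{\pi\in A^\circ\}$ we have $\tilde u_0^A=\tilde u_0$. This gives the first inequality.

For the second, let $M>0$ and
$$
v_t=\max(u^A_t,u_t-M).
$$
Since $v-u$ is bounded, $v$ is a flat, and its measure is $\mu$. On the plurifine open set
$$
O_M=\{u_0^A>u_0-M+2L(L+1)\}
$$
we have $v_t=u_t^A$ for $|t|\leq L+1$. For $g=q$ the infimum in \eqref{infconv} is attained with $|a|\leq L$. Hence $\tilde v_t=\tilde u_t^A$ on $O_M$ for $|t|\leq1$, and the gradient of $\tilde v_t$ at $t=0$ lies in $A$ there. Therefore
$$
\mu(A)\geq\int_{O_M}\omega^n_{\tilde v_0}=\int_{O_M}\omega^n_{\tilde u_0^A}.
$$
As $M\to\infty$ the sets $O_M$ increase to $\{u_0^A>-\infty\}$, and the right hand side tends to $\vol u_0^A$.
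\end{proof}

Let now $A$ and $B$ be compact convex sets that meet $\Delta$, and let $0<s<1$. The concavity of $\hat u_p$ gives
\be\label{mink}
u_0^{(1-s)A+sB}\geq(1-s)u_0^A+su_0^B .
\ee
We apply this to the closed $\delta$-neighbourhoods of $A$ and $B$. Using Proposition \ref{mass} and the monotonicity and concavity of $\vol^{1/n}$, and letting $\delta\to0$, we arrive at the Brunn--Minkowski inequality
\be\label{BM}
\mu\big((1-s)A+sB\big)^{1/n}\geq(1-s)\mu(A)^{1/n}+s\mu(B)^{1/n}.
\ee
The exponent is given by the dimension of $X$, whatever the value of $k$.

Theorem \ref{rank} follows from \eqref{BM} by an argument going back to Borell, \cite{Bo}. We may assume that $d=\dim\Delta>0$. By \eqref{BM}, the function $m(p,r)=\mu(\bar B(p,r))^{1/n}$ is concave on $\Delta\times(0,\infty)$. Hence
$$
\mu(\bar B(p,r))\geq(r/\diam\Delta)^n,\qquad p\in\Delta,\quad r\leq\diam\Delta .
$$
So $\mu$ has support $\Delta$. Since there are $cr^{-d}$ disjoint balls of radius $r$ with centers in $\Delta$, it also follows that $d\leq n$.

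A nonnegative concave function on $\Delta$ is bounded by a constant times its $L^n$-norm. Applied to $m(\cdot,r)$ this gives $\mu(\bar B(p,r))\leq Cr^d$. Thus $\mu$ has a bounded density $f$, which we take to be its lower density. Up to a constant factor,
$$
f(p)^{1/n}r^{d/n}=\liminf_{\epsilon\to0}\epsilon^{-d/n}m(p,\epsilon r),
$$
so this function is concave in $(p,r)$. If $d<n$, we subtract $r$ and maximize over $r$, and find that $f^{1/(n-d)}$ is concave. If $d=n$, write an interior point $p$ as a proper convex combination of an arbitrary $p'\in\Delta$ and some $p''\in\Delta$. Taking $r'=1$ and $r''\to0$ gives $f(p)\geq f(p')$, so $f$ is constant in the interior. This completes the proof of Theorem \ref{rank}.

\section{Flats of maximal rank, and torus actions.}

For an $\omega$-psh function $\phi$ let
$$
\deg\phi=\int_{\{\phi>-\infty\}}\omega_\phi\wedge\omega^{n-1}.
$$
This is a mixed non-pluripolar mass, so it is monotone and affine in $\phi$. We will use the following result, \cite[Lemma 4.3]{DDL3}.

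\begin{lma}[Darvas--Di Nezza--Lu]\label{sub}
Let $\phi\leq\psi$ be $\omega$-psh, and let $b>1$ satisfy $b^n(\vol\psi-\vol\phi)<\vol\psi$. Then $\phi\geq\eta/b+(1-1/b)\psi$ for some $\omega$-psh function $\eta$.
\end{lma}

Let $u_t$, $t\in\R^n$, be a flat of rank $n$, so that $\mu$ is the normalized Lebesgue measure on $\Delta$.

\begin{lma}\label{degree}
If $A\subset\Delta$ is compact and convex and meets $\Delta'$, then $\deg u_0^A\leq C\diam A$.
\end{lma}
\begin{proof}
Put $\psi=u_0^A$. Since $\vol u_0=1$, Lemma \ref{sub} applies to the pair $u_0-\sup u_0\leq0$ for every $b$. By monotonicity this gives $\int\omega_\psi\wedge\omega_{u_0}^{n-1}\geq\deg\psi$. The set $A$ lies in a translate of $\epsilon\Delta$, where $\epsilon=C\diam A$. By \eqref{mink} and Proposition \ref{mass},
$$
(1-s)^n+ns(1-s)^{n-1}\deg\psi\leq\vol\big((1-s)u_0+s\psi\big)\leq\mu\big((1-s)\Delta+sA\big)\leq(1-s+s\epsilon)^n .
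$$
It remains to compare derivatives at $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{max}(a)]
By the lemma $\deg\hat u_p=0$ for $p\in\Delta'$. In other words, $\omega_{\hat u_p}$ is carried by a pluripolar set. For $p,p'\in\Delta'$ and $0<s<1$ let
$$
\phi=(1-s)\hat u_p+s\hat u_{p'}\leq\hat u_{(1-s)p+sp'}=\psi .
$$
Then $\log(e^\phi+e^\psi)-\psi$ is bounded, so $\log(e^\phi+e^\psi)$ also has degree zero. Local regularization and Fatou's lemma give
$$
\omega+i\ddbar\log(e^\phi+e^\psi)\geq\frac{e^{\phi+\psi}}{(e^\phi+e^\psi)^2}\,i\partial(\phi-\psi)\wedge\dbar(\phi-\psi).
$$
The left hand side is carried by a set of Lebesgue measure zero. Hence the gradient of $\phi-\psi\in W^{1,1}(X)$ vanishes almost everywhere, and $\phi-\psi$ is constant.

So if $\kappa(p)=-\int\hat u_p\,\omega^n$, then $\hat u_p+\kappa(p)$ is affine in $p\in\Delta'$. Choose a nondegenerate simplex in $\Delta'$. Outside the pluripolar set where $\hat u$ is infinite at one of its vertices, we can write $\hat u_p=h_0+\sum p_jh_j-\kappa(p)$. The statement follows, with $\Phi$ the Legendre transform of $\kappa$.
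\end{proof}

\begin{proof}[Proof of Theorem \ref{max}(b)]
Suppose first that $[\omega]\in NS_\R(X)$. Then $[\omega]$ is a positive combination of very ample classes, by Kodaira's theorem, and we use the example of \cite{DM} with real coefficients. Choosing the hyperplane sections generically, we get $\omega$-psh functions $\phi_0,\dots,\phi_n$ such that the $\omega_{\phi_j}$ are effective real divisors with no common point. For $N$ large the functions $e^{N\phi_j}$ are of class $C^2$. Put
$$
u_t=\frac1N\log\Big(e^{N\phi_0}+\sum_{j=1}^ne^{N(\phi_j+t_j)}\Big).
$$
Off the divisors, $\Omega_u$ is locally a multiple of a pullback of the Fubini--Study form on ${\mathbb P}^n$. So $\Omega_u^{n+1}=0$, and $u$ is a flat, with $\Delta$ the standard simplex. Since $\omega_{u_t}\leq e^{C(1+|t|)}\omega$, we have $K(u_t)\leq C(1+|t|)$. The slopes are finite by \eqref{slope}.

For the converse we adapt Li's proof that rays of finite K-energy slope are maximal, \cite{CLi}. Choose a unit vector $\theta$ such that $\theta\cdot p$ attains its maximum $\sigma^+$ on $\Delta$ at a single point. Let $\ell_t=u_{t\theta}$ for $t\geq0$, and let $A_\sigma=\{p\in\Delta;\ \theta\cdot p\geq\sigma\}$. Then $\diam A_\sigma\to0$ as $\sigma\to\sigma^+$, and by the minimax theorem
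$$
\psi_\sigma:=\inf_{t>0}(\ell_t-t\sigma)=u_0^{A_\sigma}.
$$
Fix $\sigma_0<\sigma_1<\sigma^+$, and put $\psi=\psi_{\sigma_1}$. It has positive mass by Proposition \ref{mass}.

Demailly's regularization, \cite{De}, gives functions $\psi^{(m)}$ and numbers $\epsilon_m\to0$ such that $\phi_m=(1-\epsilon_m)\psi^{(m)}$ is $\omega$-psh. Locally $\psi^{(m)}=m^{-1}\log\sum|f_i|^2+O(1)$, where the $f_i$ generate the ideal of holomorphic germs $f$ with $|f|^2e^{-m\psi}$ integrable. Thus $\{\phi_m=-\infty\}$ is analytic, and $e^{m(\psi^{(m)}-\psi)}$ is integrable. Consider the subgeodesic
$$
\ell^m_t=\max(\ell_t,\phi_m+t\sigma_1).
$$
Since $\ell_t\geq\psi+t\sigma_1$ and $\ell_t\geq\ell_0-Lt$,
\be\label{gain}
0\leq\ell_t^m-\ell_t\leq(\psi^{(m)}-\psi)_++\epsilon_m|\ell_0|+2L\epsilon_mt .
\ee

Let $\rho_t$ be the ray from $0$ at bounded distance from $\ell_t$. By hypothesis $\Ent(\rho_t)\leq C(1+t)$. The inequality $D(\rho_t,\ell_t^m)\geq0$ can be written
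$$
E(\ell_t^m)-E(\ell_t)\leq D(\rho_t,\ell_t)+\int_X(\ell^m_t-\ell_t)\,\omega_{\rho_t}^n ,
$$
and the first term on the right is bounded. We insert \eqref{gain} and use Jensen's inequality,
$$
\int f\,\omega_{\rho_t}^n\leq\Ent(\rho_t)+\log\int e^f\omega^n,
$$
with $f=m(\psi^{(m)}-\psi)_+$ and with $f=|\ell_0|$. The result is
\be\label{small}
\lim_{t\to\infty}\big(E(\ell_t^m)-E(\ell_t)\big)/t\leq C(1/m+\epsilon_m).
\ee

Let $\psi^m_\sigma=\inf_{t>0}(\ell^m_t-t\sigma)$. Then $\psi_\sigma^m\geq\psi_\sigma$ for all $\sigma$, $\psi_\sigma^m\geq\phi_m$ for $\sigma\leq\sigma_1$, and $\psi^m_\sigma\equiv-\infty$ for $\sigma>\sigma^+$. The slope formula for subgeodesic rays of at most linear growth, \cite[Section 2]{DM}, says that
$$
\lim_{t\to\infty}E(\ell^m_t)/t=\sigma^++\int_{-\infty}^{\sigma^+}(\vol\psi_\sigma^m-1)\,d\sigma ,
$$
and likewise for $\ell_t$. So the left hand side of \eqref{small} is the integral of the nonnegative function $\vol\psi^m_\sigma-\vol\psi_\sigma$. For $m$ large there is therefore $\sigma\in[\sigma_0,\sigma_1]$ with
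$$
\vol\psi_\sigma^m-\vol\psi_\sigma<2^{-n}\vol\psi\leq2^{-n}\vol\psi^m_\sigma .
$$
Lemma \ref{sub} gives $\psi_\sigma\geq(\eta+\phi_m)/2$ for some $\omega$-psh $\eta$. By Lemma \ref{degree},
$$
\deg\phi_m\leq2\deg\psi_\sigma\leq C\diam A_{\sigma_0}.
$$

The part of $\omega_{\phi_m}$ on the analytic set $\{\phi_m=-\infty\}$ is a real divisor. The rest is a closed positive current of mass $\deg\phi_m$. Hence the distance from $[\omega]$ to $NS_\R(X)$ is at most $C\diam A_{\sigma_0}$. Letting $\sigma_0\to\sigma^+$ we get $[\omega]\in NS_\R(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
A compact torus of dimension $k$ in $\Aut_{red}(X)$ acts in a Hamiltonian way for an invariant K\"ahler form in $[\omega]$. It gives a flat of rank $k$ whose lines are induced by holomorphic fields, \cite[Section 3]{B22}.

Conversely, let $u$ be a flat of rank $k$ with $K_++K_-=0$ on all lines. We may assume that it is defined on $\R^k$ and that $E(u_t)=0$. Let $V_j$ be the field given by Theorem \ref{kernel} for the $j$th coordinate axis.

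The same field satisfies \eqref{ker} for every parallel line of the flat. To see this, compose the difference of the two lines with the map $\Psi$ of Section 3. We get a bounded function on $\C\times X$ that is subharmonic in $\tau$, and so is independent of $\tau$.

It follows that the positive current $\Omega_u$ on $\C^k\times X$ is annihilated by the fields $\partial/\partial\tau_j-V_j$. Being closed, it is also annihilated by their brackets, and \eqref{faithful} shows that the $V_j$ commute. They are linearly independent over $\R$, because the rank is $k$. Their flows for imaginary time thus generate an abelian subgroup $T$ of $\Aut_{red}(X)$ of dimension $k$, which fixes $u_0$.

It remains to see that $T$ has compact closure. For $g\in T$ we have $d_1(g^*0,0)\leq2d_1(u_0,0)$. The character $\chi(g)=K(g^*0)$ is therefore bounded from below on $T$, and so it vanishes there. Hence the metrics $g^*\omega$ have bounded entropy, and they clearly have bounded scalar curvature. Theorem \ref{CC}(b), with $\beta=0$, bounds $\tr_\omega g^*\omega$ in every $L^p$. By Morrey's inequality the group $T$ is equicontinuous, so its closure is a compact torus of dimension at least $k$.
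\end{proof}

\end{document}
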